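\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{On the proportion of $n$-gons in a Poisson line mosaic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bE}{{\mathbb E}\,}
\newcommand{\D}{{\rm d}}
\newcommand{\ii}{{\rm i}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cL}{{\mathcal L}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
In the mosaic induced by a stationary, isotropic Poisson line process, the proportion of triangles was found by Miles in 1964 and that of quadrilaterals by Tanner in 1983. We determine the proportion of $n$-gons for every $n$. The generating function is given by a single integral of the square of a Heun function. Each proportion is a finite rational combination of alternating multiple zeta values, and we write out the value for pentagons. We also obtain the distributions of the number of sides of the zero cell and of the perimeter of the typical cell. For all smooth, positive directional densities, we find the exact asymptotics of the proportions as $n\to\infty$.
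\end{abstract}

\section{Introduction}\label{sec1}

A stationary Poisson line process $\widehat X$ in $\R^2$, whose lines are not all parallel, cuts the plane into convex polygons. These are the {\em cells} of a random mosaic $X$. Reitzner and Schneider \cite{RS16} proved, in every dimension and under mild conditions on the directions, that almost surely each combinatorial type of a simple polytope occurs infinitely often among the cells of such a mosaic. Schneider \cite{Sch18} then showed that each type has a positive density. This leaves the question of what the densities are.

The question is open even for the isotropic process in the plane, which has been studied since Goudsmit \cite{Gou45}. Here the proportion of $n$-gons is $\bP\{N=n\}$, where $N$ is the number of sides of the typical cell $Z$. Miles \cite{Mil64} and Tanner \cite{Tan83} found, respectively,
\begin{equation}\label{1.1}
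\bP\{N=3\}=2-\frac{\pi^2}{6},\qquad \bP\{N=4\}=\pi^2\log 2-\frac13-\frac{7\pi^2}{36}-\frac72\zeta(3).
\end{equation}
For the number $N_0$ of sides of the {\em zero cell} $Z_0$, the cell containing the origin, it is known that $\bP\{N_0=3\}=\pi^2(25-36\log 2)/6$; see \cite{Mil73}. To our knowledge, no further value of either distribution has been determined. For general $n$ there are simulations \cite{CM76,Geo87}, and Calka \cite{Cal03} has expressed the probabilities as multiple integrals over the parameters of an $n$-gon. The monograph \cite{HS24} surveys the subject. In this paper we determine both distributions completely.

We work under one of the following assumptions.\\[1mm]
{\bf Assumption (A):} The directional distribution of $\widehat X$ has a positive, twice continuously differentiable density.\\[1mm]
{\bf Assumption (B):} The process $\widehat X$ is isotropic, and the mean number of its lines meeting a convex body is the perimeter of that body.

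The second part of (B) only fixes the unit of length. Clearly (B) implies (A).

For $0\le x\le 1$ and $z\in\C$, put $D_0(x)=1$ and
\begin{equation}\label{1.2}
D_r(x)=\Big(\frac{1-x}{1+x}\Big)^r\sum_{1=m_0<m_1<\dots<m_r}\ \prod_{j=1}^r\frac{1-(-x)^{m_j-m_{j-1}}}{m_j^2-1},\qquad
D(z,x)=\sum_{r=0}^\infty D_r(x)z^r,
\end{equation}
where the $m_j$ are integers. We shall see that $D(z,x)=F(1)$, where $F(w)=w+O(w^2)$ is the power series solution of
\begin{equation}\label{1.3}
w^2F''+wF'-F=\frac{z(1-x)\,w}{(1-w)(1+xw)}\,F.
\end{equation}
The quotient $F(w)/w$ is a Heun function.

\begin{theorem}\label{Thm1}
Under assumption {\rm (B)}, for all $z\in\C$,
$$ \bE z^N=z^2-z^2(1-z)\int_0^1D(z,x)^2\,\D x.$$
Equivalently, for all $n\ge 3$,
$$ \bP\{N\ge n\}=\sum_{i+j=n-3}\int_0^1D_i(x)D_j(x)\,\D x.$$
\end{theorem}

\begin{theorem}\label{Thm2}
Under assumption {\rm (B)}, for all $z\in\C$,
$$ \bE z^{N_0}=2\int_0^z\sin^2\big(\pi\sqrt{1-t}\,\big)\,\D t-\pi^2z^3(1-z)\int_0^1\Big(\frac{1-x}{1+x}\Big)^3D(z,x)^2\,\D x.$$
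\end{theorem}

All coefficients of these series can be evaluated in finite terms. An {\em alternating multiple zeta value} of {\em weight} $s_1+\dots+s_j$ is a convergent sum
$$\sum_{n_1>\dots>n_j\ge1}\frac{\epsilon_1^{n_1}\cdots\epsilon_j^{n_j}}{n_1^{s_1}\cdots n_j^{s_j}}$$
with positive integers $s_i$ and signs $\epsilon_i=\pm1$. Let $\cZ_m$ be the rational vector space spanned by $1$ and these values of weight at most $m$.

\begin{theorem}\label{Thm3}
Under assumption {\rm (B)}, we have $\bP\{N=n\}\in\cZ_{n-1}$ and $\bP\{N_0=n\}\in\cZ_n$ for all $n\ge3$, and the rational coefficients can be computed in finitely many steps. In particular, with ${\rm Li}_4(1/2)=\sum_{j\ge1}2^{-j}j^{-4}$,
\begin{align*}
\bP\{N=5\}&=\frac19-\frac{49\pi^2}{54}+\frac{233\pi^4}{720}+\frac{8\pi^2}{3}(\log2-\log^22)-\frac43\log^42\\
&\qquad-\frac{28}{3}\zeta(3)-32\,{\rm Li}_4(1/2)=0.189601\ldots,\\
\bP\{N_0=4\}&=\pi^2\Big(8\log^22+14\log2-\frac{2\pi^2}{3}-\frac{111}{16}\Big)=0.300513\ldots
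\end{align*}
\end{theorem}

Bonnet, Calka and Reitzner \cite{BCR18} showed, for well spread directions, that the logarithm of the probability that the typical cell in $\R^d$ has $n$ facets is $-\frac{2}{d-1}n\log n+O(n)$. They asked whether the remainder has the form $cn+\Theta(\log n)$. For $d=2$, under (A), the next theorem shows that it is $cn-\frac32\log n+O(1)$. In the isotropic case, the asymptotic behavior was found earlier by Hilhorst and Calka \cite{HC08}, by means of a formal expansion.

\begin{theorem}\label{Thm4}
Under assumption {\rm (A)}, with the constants $K,S>0$ defined in {\rm (\ref{2.3})},
$$ \bP\{N=n\}\sim\frac Kn\,\frac{S^{2n}}{(2n)!}\qquad\mbox{as }n\to\infty.$$
Under assumption {\rm (B)},
$$ \bP\{N=n\}\sim\frac{4}{3\pi^2n}\,\frac{(2\pi)^{2n}}{(2n)!},\qquad \bP\{N_0=n\}\sim\frac{n}{3\pi^2}\,\frac{(2\pi)^{2n}}{(2n)!}.$$
\end{theorem}

Given $N$, the perimeter $U$ of $Z$ has a gamma distribution \cite{Mil64}. Therefore we also obtain the distribution of $U$.

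\begin{theorem}\label{Thm5}
Under assumption {\rm (B)}, for $t\ge0$,
$$ \bP\{U>t\}=e^{-t}\sum_{i,j\ge0}\frac{t^{i+j}}{(i+j)!}\int_0^1D_i(x)D_j(x)\,\D x.$$
As $t\to\infty$, this is asymptotic to $2(3\pi)^{-3/2}\,t^{-5/2}\exp\big(-t+3(\pi^2t)^{1/3}\big)$.
\end{theorem}

The proofs rest on two observations. After a Fourier transform of the condition that a polygon closes up, the generating function of all convex polygons becomes the trace of the monodromy matrix of a Hill equation. In the isotropic case, this matrix is a product of two unipotent matrices, and this produces the square in Theorem \ref{Thm1}. The description of cells by side lengths and directions is classical \cite{Mil73,Geo87,Cal03}. Our Hill equation is of Ince's type, and the square reflects the known coexistence of periodic solutions of such equations \cite[Chapter 7]{MW66}.

\section{Notation and explanations}\label{sec2}

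For the notions from stochastic geometry we refer to \cite{SW08}. Let $\nu(\theta)=(\cos\theta,\sin\theta)$ and $H(\theta,h)=\{y\in\R^2:\langle y,\nu(\theta)\rangle=h\}$. Under (A), the intensity measure of $\widehat X$ is
$$ \frac12\int_0^{2\pi}\int_\R{\bf 1}\{H(\theta,h)\in\cdot\,\}\,\D h\,f(\theta)\,\D\theta$$
with a positive, $\pi$-periodic function $f$ of class $C^2$. Put
$$ g(\theta)=\frac14\int_0^{2\pi}|\sin(\theta-t)|f(t)\,\D t,\qquad \gamma=\frac12\int_0^{2\pi}fg\,\D\theta.$$
A segment of length $l$ orthogonal to $\nu(\theta)$ is met by $2lg(\theta)$ lines in the mean. Almost every line that meets a convex polygon meets two of its sides. Hence a convex polygon with outer normals $\nu(\theta_j)$ and side lengths $l_j$ is missed by $\widehat X$ with probability $\exp(-\sum l_jg(\theta_j))$.

The number $\gamma$ is the intensity of the vertices of $X$. It is also the intensity of the cells, since each vertex is the rightmost vertex $r(P)$ of exactly one cell $P$. For translation invariant measurable functions $\Phi\ge0$, the typical cell and the zero cell satisfy
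\begin{align}
\gamma\,\bE\Phi(Z)&=\bE\sum_{P\in X}\Phi(P)\,{\bf 1}\{r(P)\in[0,1]^2\},\label{2.1}\\
\bE\Phi(Z_0)&=\gamma\,\bE[\Phi(Z)\,{\rm area}(Z)];\label{2.2}
\end{align}
see \cite[Section 4.1 and Theorem 10.4.1]{SW08}. By ergodicity, $\bP\{N=n\}$ is almost surely the limiting proportion of $n$-gons in large discs; compare \cite{Sch18}. The constants in Theorem \ref{Thm4} are
\begin{equation}\label{2.3}
S=\int_0^{2\pi}\sqrt{f/g}\,\D\theta,\qquad K=\frac{2S}{3\pi\gamma\sqrt{\det Q}},\qquad\mbox{where }Q=\int_0^{2\pi}f^{1/2}g^{-5/2}\,\nu\nu^{\sf T}\,\D\theta.
\end{equation}
Under (B) we have $f=g=1$, $\gamma=\pi$, $S=2\pi$ and $\sqrt{\det Q}=\pi$.

For Theorem \ref{Thm3} we need iterated integrals. Let $a=(a_1,\dots,a_j)$ be a word of length $|a|=j$ with letters in $(-\infty,0]\cup\{1\}$, and let $0<w<1$. If all letters are zero, put $I(a;w)=(\log w)^j/j!$; this includes the empty word. Otherwise, put
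$$ I(a;w)=\int_0^w I(a_2,\dots,a_j;t)\,\frac{\D t}{t-a_1}.$$
The word is {\em admissible} if it is empty or if $a_1\ne1$ and $a_j\ne0$. In that case $I(a;1)$ converges, and $I(a;w)-I(a;1)=O(\sqrt{1-w})$. We use the following standard facts; see \cite{Gon01,Pan15}.

\vspace{1mm}
\noindent(I1) A product $I(a;w)I(b;w)$ is a sum of integrals whose words have length $|a|+|b|$ and use the same letters. Every $I(a;w)$ is a rational combination of products $I(b;w)\log^iw\,\log^m(1-w)$, where $b$ is admissible, uses letters of $a$, and $|b|+i+m=|a|$. If $1$ is not a letter of $a$, then $m=0$.

\vspace{1mm}
\noindent(I2) If the letters of an admissible word depend on a parameter, then, with $a_0=1$ and $a_{j+1}=0$,
$$ \D I(a;1)=\sum_{i=1}^jI(a_1,\dots,\widehat{a_i},\dots,a_j;1)\,\big[\D\log(a_{i-1}-a_i)-\D\log(a_{i+1}-a_i)\big].$$
Here the hat denotes omission, and $\D\log$ of an identically vanishing difference is read as zero. If the shortened word is not admissible, the bracket vanishes and the term is left out.

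\vspace{1mm}
\noindent(I3) The space $\cZ_m$ is spanned by the numbers $I(a;1)$, where $a$ is admissible, has letters in $\{0,1,-1\}$, and $|a|\le m$. In particular, $\cZ_i\cZ_j\subset\cZ_{i+j}$.

\vspace{1mm}
The letter $C$ denotes positive constants, which do not depend on $n$ or on the Fourier variable $k$ and may change from line to line.

\section{Proofs of the theorems}\label{sec3}

Let $T_n=\{\theta\in\R^n:0<\theta_1<\dots<\theta_n<2\pi\}$. For $\theta\in T_n$ we write $\theta_{n+1}=\theta_1+2\pi$ and $s_j=\sin(\theta_{j+1}-\theta_j)$. For a continuous, $2\pi$-periodic function $V:\R\to\C$, define
$$ \Delta_n[V]=\int_{T_n}\prod_{j=1}^ns_jV(\theta_j)\,\D\theta.$$
The integration extends over all of $T_n$, so a factor $s_j$ may be negative. For $k\in\R^2$, let
$$ V_k(\theta)=\frac{f(\theta)}{g(\theta)+\ii\langle k,\nu(\theta)\rangle}.$$
A direct estimate gives
\begin{equation}\label{3.1}
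\int_0^{2\pi}|V_k|\,\D\theta\le C\,\frac{\log(2+|k|)}{1+|k|}.
\end{equation}

\begin{lemma}\label{Lem1}
Let $n\ge3$. Under {\rm (A)},
\begin{equation}\label{3.2}
\bP\{N=n\}=\frac1{4\pi^2\gamma}\int_{\R^2}\Delta_n[V_k]\,\D k.
\end{equation}
Under {\rm (B)}, we have $\bP\{N_0=n\}=(4\pi^2)^{-1}\int_{\R^2}\Gamma_n(k)\,\D k$, where
$$ \Gamma_n(k)=\frac12\int_{T_n}\ \sum_{i<j}V_k(\theta_i)V_k(\theta_j)\sin(\theta_j-\theta_i)\ \prod_{m=1}^ns_mV_k(\theta_m)\,\D\theta.$$
\end{lemma}

\begin{proof}
Write $\nu_j=\nu(\theta_j)$ and $g_j=g(\theta_j)$. By (\ref{2.1}) and the Slivnyak--Mecke formula \cite[Corollary 3.2.3]{SW08},
\begin{equation}\label{3.3}
\gamma\,\bE[\Phi(Z){\bf 1}\{N=n\}]=\int_{T_n}\Big(\int\Phi(P)\,e^{-\sum l_jg_j}\,\D h_1\cdots\D h_n\Big)\prod_{j=1}^nf(\theta_j)\,\D\theta.
\end{equation}
The inner integral extends over those $h$ for which $P=\bigcap_j\{y:\langle y,\nu_j\rangle\le h_j\}$ is an $n$-gon with $r(P)\in[0,1]^2$, and $l_1,\dots,l_n$ are the side lengths of $P$. We may assume that no two of the $\nu_j$ are parallel.

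Suppose first that all gaps $\theta_{j+1}-\theta_j$ are less than $\pi$. The polygons with these normals correspond to the points $y_0=r(P)$ and the positive solutions of $\sum l_j\nu_j=0$. Their vertices are $y_j=y_{j-1}+l_j\nu(\theta_j+\pi/2)$, and
$$h_n=\langle y_0,\nu_n\rangle,\qquad h_{j+1}=\langle y_j,\nu_{j+1}\rangle\quad(0\le j\le n-2).$$
The linear map $(y_0,l_1,\dots,l_{n-2})\mapsto(h_n,h_1,\dots,h_{n-1})$ is thus block triangular, with absolute determinant $s_ns_1\cdots s_{n-2}$. For $\Phi=1$, the inner integral in (\ref{3.3}) therefore equals $s_1\cdots s_n\,\rho(0)$, where
$$ \rho(y)=\frac1{|s_{n-1}|}\int_{\R^{n-2}}{\bf 1}\{l_1,\dots,l_n>0\}\,e^{-\sum l_jg_j}\,\D l_1\cdots\D l_{n-2}$$
and $l_{n-1},l_n$ are determined by $\sum l_j\nu_j=y$. The same holds if some gap exceeds $\pi$. In that case the $\nu_j$ lie in an open halfplane, and both the inner integral and $\rho(0)$ vanish.

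The function $\rho$ is continuous by dominated convergence, because $l_{n-1}$ and $l_n$ are nonconstant affine functions of $(l_1,\dots,l_{n-2})$. It is a density of the image of the measure $e^{-\sum l_jg_j}\D l$ on $(0,\infty)^n$ under $l\mapsto\sum l_j\nu_j$. Its Fourier transform is therefore $\prod_j(g_j+\ii\langle k,\nu_j\rangle)^{-1}$. By (\ref{3.1}) and $n\ge3$, this is integrable over $(\theta,k)\in T_n\times\R^2$. Fourier inversion at $0$ and Fubini's theorem give (\ref{3.2}).

For the zero cell we use (\ref{2.2}) and ${\rm area}(P)=\frac12\sum_{i<j}l_il_j\sin(\theta_j-\theta_i)$. Under (B), a factor $l_il_j$ in the integrand multiplies the Fourier transform by $V_k(\theta_i)V_k(\theta_j)$. Since $|V_k|\le1$, the same argument applies.
\end{proof}

We write the Hill equation $y''+y=zVy$ as a system for $(y,y')^{\sf T}$, with coefficient matrix
$$ A(\theta)=\begin{pmatrix}0&1\\-1&0\end{pmatrix}+zV(\theta)J,\qquad J=\begin{pmatrix}0&0\\1&0\end{pmatrix}.$$
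Let $M(t,s)$ be its transfer matrix from $s$ to $t$. For one estimate we also need the number $\Delta_n^+[V]$, which is defined as $\Delta_n[V]$, but with $\theta_{j+1}-\theta_j$ in place of $s_j$.

\begin{lemma}\label{Lem2}
For all $z\in\C$, we have $\tr M(2\pi,0)=2+\sum_{n\ge1}\Delta_n[V]z^n$. The same holds for the equation $y''=zVy$, with $\Delta_n^+[V]$ in place of $\Delta_n[V]$.
\end{lemma}

\begin{proof}
Let $R(t-s)$ be the transfer matrix for $z=0$. Iterated variation of constants gives the everywhere convergent series
$$ M(2\pi,0)=R(2\pi)+\sum_{n\ge1}z^n\int_{T_n}R(2\pi-\theta_n)JR(\theta_n-\theta_{n-1})J\cdots JR(\theta_1)\prod_{j=1}^nV(\theta_j)\,\D\theta.$$
We have $\tr R(2\pi)=2$ and $J=e_2e_1^{\sf T}$. Moreover, $e_1^{\sf T}R(t)e_2$ equals $\sin t$ for the first equation and $t$ for the second. Taking traces gives the assertion.
\end{proof}

In the next two lemmas we assume (B) and take
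$$V(\theta)=\frac1{1+\ii\kappa\cos\theta},\qquad\kappa\ge0.$$
We write $\Delta(z,\kappa)=\tr M(2\pi,0)=2+\sum\Delta_n(\kappa)z^n$. Translating the argument of $V$ replaces $M(2\pi,0)$ by a conjugate matrix. Hence $\Delta_n[V_k]=\Delta_n(|k|)$. We introduce $x\in[0,1)$ and $c$ by
\begin{equation}\label{3.4}
\kappa=\frac{2\sqrt x}{1-x},\qquad c=\frac1{\sqrt{1+\kappa^2}}=\frac{1-x}{1+x},\qquad\mbox{so that}\quad c\,(1-x)^2\,\kappa\,\D\kappa=2\,\D x.
\end{equation}

\begin{lemma}\label{Lem3}
For all $z\in\C$ and $\kappa\ge0$,
$$\Delta(z,\kappa)=2-\pi^2c\,(1-x)^2\,z^2(1-z)\,D(z,x)^2.$$
\end{lemma}

\begin{proof}
Since $0\le c(1-(-x)^j)\le1$ for $j\ge1$, the series for $D(z,x)$ is majorized, uniformly in $x$, by the expansion of
\begin{equation}\label{3.5}
\prod_{m\ge2}\Big(1+\frac{|z|}{m^2-1}\Big).
\end{equation}
In particular, $D$ is continuous, and we may assume that $x>0$.

The factor in front of $F$ on the right side of (\ref{1.3}) is $zc\sum_{j\ge1}(1-(-x)^j)w^j$. Thus $F=\sum_{m\ge1}\alpha_mw^m$ with $\alpha_1=1$ solves (\ref{1.3}) if
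$$ (m^2-1)\alpha_m=zc\sum_{j=1}^{m-1}\big(1-(-x)^{m-j}\big)\alpha_j.$$
Iterating this relation, we see that $\sum\alpha_m$ converges absolutely and that $F(1)=D(z,x)$.

Now substitute $w=\ii e^{\ii\theta}/\sqrt x$. Then
$$ \frac{\D}{\D\theta}=\ii w\frac{\D}{\D w},\qquad 1+\ii\kappa\cos\theta=-\frac{(1-w)(1+xw)}{(1-x)w},$$
and the Hill equation becomes (\ref{1.3}). So $\Delta(z,\kappa)$ is the trace of the monodromy of (\ref{1.3}) along the circle $|w|=x^{-1/2}$. This circle encloses the singular points $0$ and $1$, but not $-1/x$. On the space of solutions on $(0,1)$, let ${\rm id}+E_0$ and ${\rm id}+E_1$ be the maps given by continuation once around $0$ and $1$, in the positive sense. Then
\begin{equation}\label{3.6}
\Delta(z,\kappa)=\tr\big(({\rm id}+E_1)({\rm id}+E_0)\big).
\end{equation}
We compute $E_0$ and $E_1$ by the method of Frobenius, using the fact that $W(y,\tilde y)=w(y\tilde y'-y'\tilde y)$ is constant for any two solutions.

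At $0$ the exponents are $\pm1$. The factor on the right side of (\ref{1.3}) begins with $z(1-x)w+z(1-x)^2w^2$. Comparing the coefficients of $w^0$ and $w^1$, we find a second solution
$$ y_0=\frac1w-z(1-x)+w\varphi_0(w)+\beta_0F(w)\log w,\qquad \beta_0=\frac12z(1-z)(1-x)^2,$$
with $\varphi_0$ holomorphic at $0$. We have $E_0F=0$, $E_0y_0=2\pi\ii\beta_0F$ and $W(F,y_0)=-2$. Hence $E_0y=-\pi\ii\beta_0W(F,y)F$ for every solution $y$.

At $1$ the exponents are $1$ and $0$. There are a holomorphic solution $G(w)=(w-1)+O((w-1)^2)$ and a solution
$$ y_1=1+(w-1)\varphi_1(w)+\beta_1G(w)\log(1-w),\qquad\beta_1=-zc,$$
with $\varphi_1$ holomorphic at $1$. Hence every solution $y$ has a limit $y(1)$, and $E_1y=2\pi\ii\beta_1y(1)G$. Letting $w\to1$, we also get $W(F,G)=F(1)$.

The maps $E_0$ and $E_1$ are nilpotent and so have trace zero. The range of $E_1E_0$ lies in the span of $G$, and
$$E_1E_0G=2\pi^2\beta_0\beta_1F(1)^2\,G.$$
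By (\ref{3.6}), $\Delta(z,\kappa)=2+2\pi^2\beta_0\beta_1D(z,x)^2$, as asserted.
\end{proof}

The next lemma reduces the zero cell to the same function $\Delta$.

\begin{lemma}\label{Lem4}
Under {\rm (B)}, for $n\ge3$,
$$ \bP\{N_0=n\}=\frac12\int_0^\infty\Delta_{n-1}(\kappa)\,c^3\kappa\,\D\kappa-\frac{\Delta_{n-1}(0)}{2n}.$$
\end{lemma}

\begin{proof}
Let $k=\kappa\nu(-\beta)$, so that $V_k(\theta)=V(\theta+\beta)$. Put $\bar\beta=\beta+2\pi$ and $\Gamma=\sum_{n\ge2}\Gamma_n(k)z^n$. Expanding the transfer matrices as in Lemma \ref{Lem2}, we see that
$$ 2\Gamma=z^2\iint_{\beta<s<t<\bar\beta}V(s)^2V(t)^2\sin(t-s)\,\tr\big[M(\bar\beta,t)JM(t,s)JM(s,\beta)\big]\,\D s\,\D t.$$
We denote derivatives with respect to the angle by a prime and with respect to $\kappa$ by a dot. From $V'=\ii\kappa V^2\sin\theta$ and $\dot V=-\ii V^2\cos\theta$ we get
$$ \kappa V(s)^2V(t)^2\sin(t-s)=V'(t)\dot V(s)-\dot V(t)V'(s).$$
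Since $A'=zV'J$ and $\dot A=z\dot VJ$, the number $2\kappa\Gamma$ is the integral over $\beta<s<t<\bar\beta$ of
$$ \tr\big[M(\bar\beta,t)\big(A'(t)M(t,s)\dot A(s)-\dot A(t)M(t,s)A'(s)\big)M(s,\beta)\big].$$
In each of the two terms we integrate over the argument of $A'$, using
$$ \frac{\partial}{\partial t}\big[M(b,t)A(t)M(t,a)\big]=M(b,t)A'(t)M(t,a).$$
The result is
$$ 2\kappa\Gamma=\int_\beta^{\bar\beta}\tr\Big[2A(\beta)M(\bar\beta,t)\dot A(t)M(t,\beta)-M(\bar\beta,t)\big(A\dot A+\dot AA\big)(t)M(t,\beta)\Big]\D t.$$
Let $M_\beta=M(\bar\beta,\beta)$. Then $\dot M_\beta=\int_\beta^{\bar\beta}M(\bar\beta,t)\dot A(t)M(t,\beta)\,\D t$. Further, $A\dot A+\dot AA=z\dot V\,{\rm id}$ and $\int_0^{2\pi}V\,\D\theta=2\pi c$. Thus
$$ \kappa\Gamma=\tr[A(\beta)\dot M_\beta]-\pi z\dot c\,\Delta.$$
Put $B=\int_0^{2\pi}\tr[A(\beta)M_\beta]\,\D\beta$. The formula for $\dot M_\beta$ shows that $\int_0^{2\pi}\tr[\dot A(\beta)M_\beta]\,\D\beta=\dot\Delta$. Since $\dot c=-c^3\kappa$, we arrive at
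\begin{equation}\label{3.7}
\kappa\int_0^{2\pi}\Gamma\,\D\beta=\frac{\partial}{\partial\kappa}(B-\Delta)+2\pi^2z\,c^3\kappa\,\Delta.
\end{equation}

We take the coefficient of $z^n$ in (\ref{3.7}) and integrate over $\kappa>0$. By Lemma \ref{Lem1}, the left side gives $4\pi^2\,\bP\{N_0=n\}$. The coefficient of $z^n$ in $B-\Delta$ is $O((\int|V|)^n)$, and by (\ref{3.1}) it tends to zero as $\kappa\to\infty$. For $\kappa=0$, the matrix $A$ is constant, with eigenvalues $\pm\ii\omega$, where $\omega=\sqrt{1-z}$. There we have
$$ \Delta=2\cos2\pi\omega,\qquad B=-4\pi\omega\sin2\pi\omega,\qquad \frac{\partial}{\partial z}(B-\Delta)=2\pi^2\Delta.$$
So the coefficient of $z^n$ in $B-\Delta$ at $\kappa=0$ is $2\pi^2\Delta_{n-1}(0)/n$. This proves the lemma.
\end{proof}

The last two lemmas concern large $n$. The first is a form of the Liouville--Green approximation.

\begin{lemma}\label{Lem5}
Let $V$ range over a set of $2\pi$-periodic functions that is bounded in $C^2$ and on which ${\rm Re}\,V$ has a positive lower bound. Then, uniformly in $V$ and $n\ge1$,
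$$ \bigg|\Delta_n[V]-\frac{2}{(2n)!}\Big(\int_0^{2\pi}\sqrt V\,\D\theta\Big)^{2n}\bigg|\le\frac{C}{\sqrt n\,(2n)!}\Big(\int_0^{2\pi}\sqrt{|V|}\,\D\theta\Big)^{2n}.$$
The same holds for $\Delta_n^+[V]$.
\end{lemma}

\begin{proof}
Consider $y''+\epsilon y=\lambda^2Vy$, where $\epsilon\in\{0,1\}$ and $\lambda\in\C\setminus\{0\}$. Let $a=V^{-1/4}$. The functions $a\exp(\pm\lambda\int_0^\theta\sqrt V)$ solve $y''=(\lambda^2V+a''/a)y$. Therefore the periodic substitution
$$ \binom{y}{y'}=T\,Y,\qquad T=\begin{pmatrix}a&a\\a'+\lambda/a&a'-\lambda/a\end{pmatrix},\qquad\det T=-2\lambda,$$
transforms our equation into
$$ Y'=\Big[\lambda\sqrt V\,{\rm diag}(1,-1)-(\epsilon+a''/a)\,T^{-1}JT\Big]Y.$$
It does not change the trace of the monodromy, and $\|T^{-1}JT\|\le C/|\lambda|$. The transfer matrix of the diagonal part over $[s,t]$ has norm at most $\exp(|\lambda|\int_s^t\sqrt{|V|})$. Put $S_*=\int_0^{2\pi}\sqrt{|V|}$. By iterated variation of constants, the trace of the monodromy differs from $2\cosh(\lambda\int_0^{2\pi}\sqrt V)$ by at most $2e^{|\lambda|S_*}(e^{C/|\lambda|}-1)$.

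We apply Cauchy's estimate to the coefficient of $\lambda^{2n}$ in this difference, on the circle $|\lambda|=2n/S_*$. It gives the bound $Cn^{-1}(eS_*/(2n))^{2n}$. Lemma \ref{Lem2} and Stirling's formula complete the proof.
\end{proof}

\begin{lemma}\label{Lem6}
Assume {\rm (A)}, and let $\chi$ be a bounded continuous function on $\R^2$ with $\chi(0)=1$. Then
$$ \int_{\R^2}\chi(k)\Delta_n[V_k]\,\D k\sim\frac{8\pi S}{3n\sqrt{\det Q}}\,\frac{S^{2n}}{(2n)!}\qquad\mbox{as }n\to\infty.$$
\end{lemma}

\begin{proof}
Let $S(k)=\int_0^{2\pi}\sqrt{V_k}$ and $S_*(k)=\int_0^{2\pi}\sqrt{|V_k|}$. Since $f$ and $g$ have period $\pi$, the odd terms in the Taylor expansion of $S(k)$ vanish, and
$$ S(k)=S-\tfrac38\langle k,Qk\rangle+O(|k|^4).$$
From $\sqrt{|V_k|}=\sqrt{f/g}\,(1+\langle k,\nu\rangle^2/g^2)^{-1/4}$ we get a number $\delta>0$ with $|S(k)|\le S_*(k)\le Se^{-\delta|k|^2}$ for $|k|\le1$. On this disc we apply Lemma \ref{Lem5} and replace $k$ by $k/\sqrt n$. By dominated convergence, the disc contributes
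$$ (1+o(1))\,\frac{2S^{2n}}{n\,(2n)!}\int_{\R^2}\exp\Big(-\frac{3\langle k,Qk\rangle}{4S}\Big)\D k,$$
which is the asserted expression.

For $|k|\ge1$ we have $|V_k|\le|V_{k/|k|}|$. Since $|\sin t|\le t$ for $t\ge0$, Lemma \ref{Lem5} gives
$$ |\Delta_n[V_k]|\le\Delta_n^+\big[\,|V_{k/|k|}|\,\big]\le Ce^{-2\delta n}S^{2n}/(2n)!.$$
So the region $1\le|k|\le n^3$ is negligible. For $|k|>n^3$, (\ref{3.1}) gives $|\Delta_n[V_k]|\le C^n|k|^{-n/2}/n!$. For $n\ge5$, this region contributes at most $C^nn^{6-3n/2}/n!$, which is also negligible, because $(2n)!/n!\le(2n)^n$.
\end{proof}

We can now prove the theorems. Let $q_r=\sum_{i+j=r}D_iD_j$ be the coefficient of $z^r$ in $D^2$, and let $q_{-1}=0$.

\begin{proof}[Proof of Theorem \ref{Thm1}]
By (\ref{3.2}) with $\gamma=\pi$, Lemma \ref{Lem3} and (\ref{3.4}), we have for $n\ge3$
$$ \bP\{N=n\}=\frac1{2\pi^2}\int_0^\infty\Delta_n(\kappa)\,\kappa\,\D\kappa=\int_0^1(q_{n-3}-q_{n-2})\,\D x.$$
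By the majorant (\ref{3.5}), $q_r$ tends to zero uniformly and faster than exponentially. Summation over $n$ gives both formulas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
We multiply the formula of Lemma \ref{Lem4} by $z^n$ and sum over $n\ge3$. Since $\Delta_1=0$, this gives
$$ \bE z^{N_0}=\frac z2\int_0^\infty(\Delta(z,\kappa)-2)\,c^3\kappa\,\D\kappa-\frac12\int_0^z(\Delta(t,0)-2)\,\D t.$$
Now insert Lemma \ref{Lem3}, (\ref{3.4}) and $\Delta(t,0)-2=-4\sin^2(\pi\sqrt{1-t})$. The interchange of sum and integral is justified by (\ref{3.5}).
\end{proof}

For single coefficients, Lemmas \ref{Lem3} and \ref{Lem4} say that
\begin{equation}\label{3.8}
\bP\{N_0=n\}=\pi^2\int_0^1c^3(q_{n-4}-q_{n-3})\,\D x-\frac{\pi^2}{2n}\big(q_{n-4}(0)-q_{n-3}(0)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Thm3}]
We use the standard method of integrating one variable at a time within a class of iterated integrals; see \cite{Bro09,Pan15}. Write $F=\sum z^rF_r$. Then $F_r(1)=D_r(x)$, and variation of constants in (\ref{1.3}) gives
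\begin{equation}\label{3.9}
F_0(w)=w,\qquad F_r(w)=\frac{1-x}2\int_0^w\Big(\frac ws-\frac sw\Big)\frac{F_{r-1}(s)}{(1-s)(1+xs)}\,\D s.
\end{equation}
Let ${\mathcal R}=\bQ[x,1/x,1/(1+x)]$. Let $\cL_r$ be the ${\mathcal R}$-module spanned by the functions $\xi I(b;x)$, where $b$ has letters in $\{0,-1\}$, $\xi\in\cZ_j$ and $j+|b|\le r$. By (I1) and (I3), $\cL_i\cL_j\subset\cL_{i+j}$. We claim that $D_r\in\cL_r$.

First, $F_r$ is a linear combination, with coefficients in ${\mathcal R}[w,1/w]$, of integrals $I(a;w)$ with $|a|\le r$ and letters in $\{0,1,-1/x\}$. Assume this for $r-1$. After decomposition into partial fractions, each term of the integrand in (\ref{3.9}) is a multiple of $I(a;s)/(s-\alpha)$ with a letter $\alpha$, or of $s^mI(a;s)$ with $m\ne-1$. A term of the first kind has the primitive $I(\alpha,a;s)$. For a term of the second kind, integration by parts leads to terms of the same two kinds with a shorter word. The constants of integration lie in ${\mathcal R}$, because the expansion of $I(a;s)$ at $0$ in powers of $s$ and $\log s$ has coefficients in $\bQ[x]$. This completes the induction.

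Now we apply (I1) and let $w\to1$. Since the limit exists, the terms containing $\log(1-w)$ contribute nothing. Hence $D_r$ is an ${\mathcal R}$-linear combination of values $I(a;1)$ with admissible words of length at most $r$. For these words, the brackets in (I2) are integer combinations of $\D x/x$ and $\D x/(1+x)$. As $x\to0$, the value $I(a;1)$ tends to zero if the letter $-1/x$ occurs. Otherwise it is a constant in $\cZ_{|a|}$. By induction on $|a|$, it follows that $I(a;1)$ is a sum of terms $\xi I(b;x)$ with $\xi\in\cZ_j$ and $j+|b|\le|a|$. This proves the claim.

Thus $q_r$ and $c^3q_r$ belong to $\cL_r$. By partial fractions and integration by parts, they have primitives in $\cL_{r+1}$. An element of $\cL_m$ has its value at $1$ in $\cZ_m$, by (I1) and (I3). Its limit at $0$, if it exists, is the constant term of its expansion in powers of $x$ and $\log x$, and this also lies in $\cZ_m$. Now Theorem \ref{Thm1}, (\ref{3.8}) and $\pi^2\in\cZ_2$ give the first assertion. Every step is a finite computation.

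It remains to carry out the first cases. We abbreviate $u=1-x$, $v=1+x$, $\zeta_j=\zeta(j)$ and $L=\log2$. Let $\ell_1,\ell_2,\ell_3,Y$ be the functions of $x$ that vanish at $0$ and satisfy
$$ \ell_1'=\frac1v,\qquad\ell_2'=\frac{\ell_1}x,\qquad\ell_3'=\frac{\ell_2}x,\qquad Y'=\frac{\ell_2}v+\frac{\ell_1^2}{2x},$$
and let $\Lambda=\ell_2-\ell_1^2/2$. From now on, $a=-\log(1-w)$ and $b=\log(1+xw)$. Then (\ref{3.9}) gives
\begin{align*}
F_1&=\frac u{2v}\Big[\Big(w-\frac1w\Big)a+\Big(w-\frac1{x^2w}\Big)b+\frac vx\Big],\qquad
D_2=\frac u2\int_0^1\frac{(1+w)F_1}{w(1+xw)}\,\D w,\\
D_3&=\frac{u^2}4\int_0^1\Big[\frac{(1-w)(1-xw)}x+uw^2\log w-\frac{u(\ell_1-b)(1-x^2w^2)}{x^2}\Big]\frac{F_1\,\D w}{w(1-w)(1+xw)}.
\end{align*}
In the last formula, the two outer integrations have been interchanged. Partial fractions and integration by parts reduce these integrals to elementary ones, to $\int_0^1(a/w)\,\D w=\zeta_2$, and to the following, which are checked by differentiating with respect to $x$:
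\begin{gather*}
\int_0^1\frac bw\,\D w=\ell_2,\qquad\int_0^1\frac{xa}{1+xw}\,\D w=\Lambda,\qquad\int_0^1\frac{ab}w\,\D w=\ell_3-\ell_1\ell_2+Y,\\
\int_0^1\frac{xa\log w}{1+xw}\,\D w=\zeta_2\ell_1-2\ell_3+Y,\qquad\int_0^1\frac{b(\ell_1-b)}{1-w}\,\D w=2Y-\ell_1\ell_2-\frac{\ell_1^3}6.
\end{gather*}
We obtain
\begin{align*}
D_1&=\frac u2\Big[\frac1x-\frac{u\ell_1}{x^2}\Big],\\
D_2&=\frac{u^2}4\Big[-\frac1x+\frac{(3-x)\ell_1}{x^2}-\frac{u^2\Lambda}{x^2}-\frac uv\Big(\zeta_2+\frac{\ell_2}{x^2}\Big)\Big],\\
D_3&=\frac{u^3}8\Big[-\frac1{x^2}+\frac{2(1-2x)\ell_1}{x^3}+\frac{u(5x-1)\Lambda}{x^3}+\frac{u^3}{x^4}\Big(2Y-\ell_1\ell_2-\frac{\ell_1^3}6\Big)\Big]\\
&\quad+\frac{u^3}{8v}\Big[\frac{(5x-3)\zeta_2}x-\frac{(1-5x+2x^2)\ell_2}{x^3}+\frac{u^2(3\zeta_2\ell_1-4\ell_3+2Y)}{x^2}+\frac{u^2(2Y-\ell_1\ell_2)}{x^4}\Big].
\end{align*}
Integration of $q_1=2D_1$ and $q_2=2D_2+D_1^2$ gives
\begin{equation}\label{3.10}
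\bP\{N\ge4\}=\zeta_2-1,\qquad\bP\{N\ge5\}=-\frac23+\frac{13}6\zeta_2-6\zeta_2L+\frac72\zeta_3,
\end{equation}
which are the results (\ref{1.1}) of Miles and Tanner. For $q_3=2D_3+2D_1D_2$ we find, with $\ell=\ell_3-\zeta_2\ell_1$,
\begin{align*}
2q_3&=-\frac{u^3}{x^2}+\frac{3u^4\ell_1}{x^3}-\frac{u^4(3-2x+3x^2)\ell_1^2}{2x^4}-\frac{u^6\ell_1^3}{3x^4}\\
&\quad+\frac{u^3}v\Big[\frac{(3x-2)\zeta_2}x-\frac{(2-6x+3x^3)\ell_2}{x^3}+\frac{2u^2Y}{x^4}-\frac{2u^2\ell}{x^2}\Big]\\
&=\Xi'+\frac1x\Big[12\ell-52Y+\frac{20}3\ell_1^3+20\ell_1^2+\frac23\ell_2+\frac{209}9\ell_1\Big]+\frac1v\Big[64(Y-\ell)+40\ell_2-\frac23\zeta_2\Big],
\end{align*}
where
\begin{align*}
\Xi&=-\frac{2(1-9x+48x^2+61x^3+3x^4)}{3x^3}\,Y+\frac{2(3+48x^2-9x^3+x^4)}{3x}\,\ell\\
&\quad+\frac{6-48x-135x^3-27x^4+7x^5}{9x^2}\,\ell_2+\frac{1-9x+45x^2-45x^4+9x^5-x^6}{9x^3}\,\ell_1^3\\
&\quad+\frac{7-33x-87x^2+87x^4+33x^5-7x^6}{18x^3}\,\ell_1^2-\frac{7-20x+20x^3-7x^4}{9x^2}\,\ell_1\\
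&\quad+\frac{2+x^3}{9x}+\frac{87x+33x^2-7x^3}9\,\zeta_2.
\end{align*}
Here $\Xi(0+)=\frac{17}9-2\zeta_2$. The remaining constants are classical polylogarithmic values (see \cite{Lew81}) or follow from them by integration by parts. At $x=1$, the functions $\ell_1,\ell_2,\ell_3,Y$ take the values $L$, $\frac12\zeta_2$, $\frac34\zeta_3$, $\frac12\zeta_2L-\frac18\zeta_3$. With
$$\eta=2\,{\rm Li}_4(1/2)+\tfrac1{12}L^4-\tfrac12\zeta_2L^2+\tfrac74\zeta_3L-\tfrac{15}8\zeta_4,$$
the integrals over $(0,1)$ are
\begin{gather*}
\int\frac{\ell_1^2}x=\frac{\zeta_3}4,\qquad\int\frac{\ell_2}v=\frac{\zeta_2L}2-\frac{\zeta_3}4,\qquad\int\frac{\ell_3}x=\frac{7\zeta_4}8,\qquad\int\frac{\ell_1^3}x=\frac{3\zeta_4}8-3\eta,\\
\int\frac Yx=\frac{5\zeta_4}{16}-\eta,\qquad\int\frac{Y-\ell_3}v=\frac{\zeta_2L^2}4-\frac{7\zeta_3L}8+\frac{5\zeta_4}{16}.
\end{gather*}
Collecting terms and using $\zeta_2^2=\frac52\zeta_4$, we get
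$$ \bP\{N\ge6\}=32\,{\rm Li}_4(1/2)+\frac43L^4-\frac{233}8\zeta_4+16\zeta_2L^2-22\zeta_2L+\frac{77}6\zeta_3+\frac{137}{18}\zeta_2-\frac79.$$
Subtracting this from $\bP\{N\ge5\}$ in (\ref{3.10}) gives the stated value of $\bP\{N=5\}$.

For the zero cell, we have $q_1(0)=3/2$ and
$$ \int_0^1c^3\,\D x=6L-4,\qquad\int_0^1c^3q_1\,\D x=3-8L-8L^2+4\zeta_2.$$
Now (\ref{3.8}) gives the known value of $\bP\{N_0=3\}$ and the stated value of $\bP\{N_0=4\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm4}]
The assertions about $N$ follow from (\ref{3.2}) and Lemma \ref{Lem6} with $\chi=1$. Assume (B), and let $\mu_n=(2\pi)^{2n}/(2n)!$. By Lemma \ref{Lem6} with $\chi(k)=(1+|k|^2)^{-3/2}$, the first term in Lemma \ref{Lem4} is asymptotic to $4\mu_{n-1}/(3n)$. By Lemma \ref{Lem5}, $\Delta_{n-1}(0)/(2n)\sim\mu_{n-1}/n$. Hence
$$\bP\{N_0=n\}\sim\frac{\mu_{n-1}}{3n}\sim\frac{n\mu_n}{3\pi^2}.\qedhere$$
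\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm5}]
For fixed $\theta$, the inner integral in (\ref{3.3}) is taken over an $(n-2)$-dimensional cone of side lengths, with a density proportional to $e^{-U}$. Thus, given $N=n$, the perimeter has the density $t^{n-3}e^{-t}/(n-3)!$. It follows that
$$ \bP\{U>t\}=e^{-t}\sum_{r\ge0}\bP\{N\ge r+3\}\,\frac{t^r}{r!},$$
and Theorem \ref{Thm1} gives the first assertion.

Put $\tau=(\pi^2t)^{1/3}$ and write the last sum as $\sum_rb_r(3\tau)^{3r}/(3r)!$. By Theorem \ref{Thm4}, $\bP\{N\ge r+3\}\sim\bP\{N=r+3\}$, and Stirling's formula gives
$$ b_r\sim\frac{4\pi^4}{3r^7}\Big(\frac4{27}\Big)^r\binom{3r}r\sim\frac{2\pi^{7/2}}{\sqrt3}\,r^{-15/2}.$$
As $\tau\to\infty$, a Poisson variable with mean $3\tau$ is divisible by $3$ with probability tending to $1/3$. For each $\varepsilon>0$, it deviates from its mean by more than $\varepsilon\tau$ only with exponentially small probability. So the sum is asymptotic to $2\cdot3^{-3/2}\pi^{7/2}\tau^{-15/2}e^{3\tau}$, which is the second assertion.
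\end{proof}

\section{Other mosaics}

Let $d\ge3$, and consider a stationary, isotropic Poisson hyperplane process in $\R^d$. Each two-dimensional face of its mosaic lies in the intersection of $d-2$ hyperplanes. By the Slivnyak--Mecke formula, the remaining hyperplanes induce in this plane a stationary, isotropic Poisson line process, whose intensity does not depend on the plane. Hence the typical two-dimensional face is distributed as $Z$, up to a rigid motion and a fixed dilatation. Theorems \ref{Thm1} and \ref{Thm3} thus give the proportion of $n$-gons among the two-dimensional faces in every dimension.

The typical cell of a stationary, isotropic planar STIT tessellation is also distributed as a dilate of $Z$, by a result of Nagel and Weiss \cite{NW05}. Our results on $N$ and $U$ therefore apply to its number of corners and to its perimeter.

The method depends on the cyclic order of the sides of a polygon. It does not determine the proportions of the combinatorial types of cells of dimension three or more.

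\end{document}
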